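# Type III factors up to elementary equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify injective type III factors with a state up to elementary equivalence, and all injective factors up to isomorphism of their Ocneanu ultrapowers. Two injective III₀ factors have isomorphic ultrapowers exactly when their flows of weights have a common measure-preserving extension. For arbitrary III₀ factors, we reduce elementary equivalence to that of a canonical tracial algebra with one distinguished element. We also show that there are continuum many first-order theories of III₁ factors, answering a question of Goldbring and Houdayer.

## 1. Introduction

"Separable" means "with separable predual". States are faithful and normal unless stated otherwise. The letter $\omega$ denotes a free ultrafilter on $\mathbb N$, and $U,V,W$ denote ultrafilters on arbitrary sets. We write $R$ and $R_\infty$ for the injective factors of types II₁ and III₁.

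Dabrowski [D] and Ando, Arulseelan, Goldbring, Hart and Sinclair [AAGHS] axiomatized W\*-probability spaces $(M,\varphi)$ in continuous logic. By the Keisler–Shelah theorem, two such spaces are elementarily equivalent ($\equiv$) exactly when they have isomorphic Ocneanu ultrapowers. The basic problem is to decide which type III factors are equivalent. To my knowledge, the best previous results are the following.

* The type of a factor is determined by its ultrapowers [AH], [AAGHS, §8].
* For $0<\lambda<1$ there are continuum many theories of III$_\lambda$ factors [GH].
* For type III₁, Goldbring and Houdayer found three theories and asked whether there are continuum many [GH, Corollary 4.11 and Question 4.9].
* For type III₀, the ultrapower $M^\omega$ is not a factor [AH, Theorem 6.18], so this class is not closed under elementary equivalence [AAGHS, §8]. The structure of $M^\omega$ and its core is studied in [AH, To], but no classification was known, even in the injective case.

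### The invariants

The core $C=c(M)=M\rtimes_{\sigma^\varphi}\mathbb R$ is generated by $M$ and unitaries $e^{itH}$ implementing $\sigma_t^\varphi$, where $H=H_\varphi$. It carries the dual flow $\theta$ and a trace $\tau$, with
$$\theta_s(H)=H-s,\qquad \tau\circ\theta_s=e^{-s}\tau,\qquad \tau(g(H))=\int g(r)e^{-r}\,dr .$$
The triple $(C,\theta,\tau)$ does not depend on $\varphi$. The *flow of weights* is the restriction of $\theta$ to the centre $Z(C)$.

The projection $p=1_{[0,\infty)}(H)$ has trace $1$. Define the **finite core**
$$F(M,\varphi)=(pCp,\ \tau,\ e^{-H}p),$$
a tracial von Neumann algebra with one distinguished contraction.

Following Haagerup and Størmer [HS], put $\hat\varphi(z)=\tau(pz)$ for $z\in Z(C)$. If $M$ is a type III factor, $\hat\varphi$ is faithful: the central support of $p$ decreases under the flow, which is conservative and ergodic. Let $r_t=d(\hat\varphi\circ\theta_{-t})/d\hat\varphi$. The **Radon–Nikodym law** $\Lambda(M,\varphi)$ is the joint distribution of $(r_t)_{t\ge0}$ under $\hat\varphi$.

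Since $\hat\varphi(\theta_{-t}z)=e^t\tau(\theta_t(p)z)$, we have
$$r_t\,p=e^t\operatorname{ctr}\big(1_{[t,\infty)}(H)\big),\tag{1}$$
where $\operatorname{ctr}$ is the centre-valued trace of $pCp$. The right side of (1) defines $\Lambda$ for every W\*-probability space. Knowing $\Lambda$ is the same as knowing the law of the centre-valued spectral distribution of $e^{-H}p$.

An extension $Y\to X$ of nonsingular flows is **measure-preserving** if there is an equivariant faithful normal conditional expectation $L^\infty(Y)\to L^\infty(X)$. Equivalently, some probability measure in the class of $Y$ has $X$-measurable Radon–Nikodym derivatives. Two flows are **similar** if they have a common measure-preserving extension. This is the nonsingular version of Aaronson's notion [Aa, Chapter 3].

### Results

**Theorem A.** *Let $M_1,M_2$ be separable injective type III factors with states $\varphi_1,\varphi_2$. The following are equivalent.*

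1. $(M_1,\varphi_1)\equiv(M_2,\varphi_2)$.
2. *$(M_1,\varphi_1)^\omega\cong(M_2,\varphi_2)^\omega$ for every $\omega$.*
3. *$M_1,M_2$ have the same type III$_\lambda$, $0\le\lambda\le1$, and $\Lambda(M_1,\varphi_1)=\Lambda(M_2,\varphi_2)$.*

**Theorem B.** *Let $M_1,M_2$ be separable injective factors. The following are equivalent.*

1. *$M_1^U\cong M_2^V$ for some $U,V$.*
2. *$M_1^\omega\cong M_2^\omega$ for every $\omega$.*
3. *Either $M_1\cong M_2$, or both have type III₀ and their flows of weights are similar.*

*The injective III₀ factors fall into continuum many classes. Those whose flow has an equivalent invariant probability measure form a single class.*

No set-theoretic hypothesis is needed for these isomorphisms. The next theorem does not assume injectivity.

**Theorem C.** *For separable type III₀ factors $M_1,M_2$,*
$$(M_1,\varphi_1)\equiv(M_2,\varphi_2)\iff F(M_1,\varphi_1)\equiv F(M_2,\varphi_2).$$

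**Theorem D.**

1. *Let $P_1,P_2$ be separable II₁ factors. If $(P_1\otimes R_\infty)^U\cong(P_2\otimes R_\infty)^V$ for some $U,V$, then $P_1\otimes R\equiv P_2\otimes R$.*
2. *There are continuum many separable III₁ factors with pairwise non-isomorphic ultrapowers, and hence with distinct theories.*
3. *Every separable III₁ factor is elementarily equivalent to continuum many pairwise non-isomorphic separable III₁ factors.*

Part 2 answers [GH, Question 4.9]. Part 3 confirms a conjecture stated in the introduction of [AG1].

The main step for Theorems A–C is Theorem 5.1. It recovers the theory of a III₀ factor from the corners $1_{[0,n)}(H)\,C\,1_{[0,n)}(H)$ of its core. The main step for Theorem D is to compute the theory of the centralizer of an ultrapower state.

## 2. Preliminaries

For $g\in L^1(\mathbb R)$ put $\sigma_g=\int g(t)\sigma^\varphi_t\,dt$. Let $M[K]$ be the set of elements with Arveson spectrum in $[-K,K]$. Let $\Sigma_K:M\to M[K]$ be smoothing by the Fejér kernel. It is contractive, fixes the centralizer $M_\varphi$, and satisfies $\Sigma_K(x)\to x$ strongly as $K\to\infty$.

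We use the following known results.

**(F1) Ultraproducts** ([AH, Theorem 4.1 and Lemma 4.14], [AAGHS, Theorem 6.1 and §8]). W\*-probability spaces form an elementary class. Its substructures are the modular-invariant von Neumann subalgebras, and its ultraproduct is the Ocneanu ultraproduct. The maps $\sigma_t$ and $\sigma_g$ act coordinatewise on ultraproducts. The algebra $M^U$ does not depend on the state, and $\varphi^U=\varphi\circ E_U$ for a canonical expectation $E_U:M^U\to M$. A factor $M$ has type I$_n$, II₁, II$_\infty$ or III$_\lambda$ ($\lambda>0$) exactly when $M^U$ is a factor of that type.

**(F2) Unitary orbits** ([CS], [HS]). For normal states, $\inf_{u}\|u\varphi u^*-\psi\|=\|\hat\varphi-\hat\psi\|$, the infimum being over unitaries. In a III₁ factor this distance is $0$. In a separable type III factor, every normal state $m$ on $Z(C)$ with $m\circ\theta_s\ge e^{-s}m$ for $s\ge0$ equals $\hat\varphi$ for some $\varphi$. One can take $\varphi$ faithful, since its support is equivalent to $1$.

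**(F3) Injective factors** ([C2], [H], [K], [CT]). Outside type III₀, a separable injective factor is determined by its type. The flows of weights of separable injective III₀ factors are exactly the properly ergodic (ergodic, not transitive) flows. For the injective III$_\lambda$ factor, $0<\lambda<1$, every rotation of the circle carrying its flow is induced by an automorphism. A separable injective tracial algebra of type II₁ with diffuse centre is isomorphic to $L^\infty[0,1]\otimes R$.

**(F4) Discrete decomposition** ([C1, §5.3], [CT], [Ta, §§XII.3–4]). Let $M$ be a separable III₀ factor and $L>0$. Then $M\cong\mathcal M=N\rtimes_\beta\mathbb Z$, where $N$ has type II$_\infty$ and diffuse centre, and has a trace with
$$\operatorname{Tr}\circ\beta=\operatorname{Tr}(e^{-f}\,\cdot),\qquad f\ge L\text{ affiliated with }Z(N).$$
(The usual statement gives some $L>0$. Reducing by a nonzero $z\in Z(N)$ with $z\beta^k(z)=0$ for $0<k<n$ multiplies the bound by $n$.)

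Let $E:\mathcal M\to N$ be the canonical expectation and $\Phi=\operatorname{Tr}\circ E$. Every normal state is equivalent to one of the form $\Phi(d\,\cdot)$ with $d\in L^1(N)_+$. Thus $(M,\varphi)\cong(s_0\mathcal Ms_0,\Phi(d\,\cdot))$, where $s_0$ is the support of $d$.

Let $u$ implement $\beta$. Define $f_0=0$ and $f_{k+1}-f_k=\beta^{-k}(f)$ for $k\in\mathbb Z$. Then
$$\operatorname{Tr}\circ\beta^k=\operatorname{Tr}(e^{-f_k}\,\cdot),\qquad \sigma_t^\Phi(xu^k)=xu^ke^{-itf_k}\quad(x\in N).\tag{2}$$

**Lemma 2.1.** *Let $(M_i,\varphi_i)$ be W\*-probability spaces.*

*(a) If $\lim_U\|\varphi_i-\psi_i\|=0$, then $\prod_U(M_i,\varphi_i)=\prod_U(M_i,\psi_i)$.*

*(b) Let $Q_i\subset M_i$ be modular-invariant subalgebras. Suppose that for each $K$ there are projections $g_i\in(M_i)_{\varphi_i}$ with $\lim_U\varphi_i(g_i)=1$ and $g_iM_i[K]g_i\subset Q_i$ for $U$-almost all $i$. Then $\prod_U(Q_i,\varphi_i)=\prod_U(M_i,\varphi_i)$.*

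*Proof.* (a) The null sequences, their multipliers and the limit states coincide.

(b) The sequence $(g_i)$ represents $1$. So for $x=(x_i)_U$ we have $\Sigma_K(x)=(g_i\Sigma_K(x_i)g_i)_U$. This lies in the von Neumann subalgebra $\prod_UQ_i$. Let $K\to\infty$. ∎

By (a) and (F2), all states on a $\sigma$-finite III₁ factor give the same theory.

**Lemma 2.2.** *Suppose $\sigma^\varphi_t=\operatorname{Ad}e^{-itb}$ with $b$ self-adjoint and affiliated with $M$. Let $0<2K<T$. For $a\in[0,T)$ put $g_a=1\{\operatorname{dist}(b,a+T\mathbb Z)>K\}$. Then every element of $g_aM[K]g_a$ commutes with the projections $1_{(a+(j-1)T,\,a+jT]}(b)$, $j\in\mathbb Z$. The average of $\varphi(g_a)$ over $a$ is $1-2K/T$.*

*Proof.* If $x\in M[K]$ and $\operatorname{dist}(I,J)>K$, then $1_I(b)x1_J(b)=0$. This gives the first claim. The second is Fubini's theorem. ∎

## 3. Two lemmas on tracial algebras

Write $L^\infty=L^\infty[0,1]$, with Lebesgue measure. The first lemma is a Feferman–Vaught theorem of the kind proved by Ben Yaacov [BY] and Farah–Ghasemi [FG]. We include a proof of the form we need.

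**Lemma 3.1.** *Let $A$ be a separable tracial von Neumann algebra.*

*(a) If $A\prec B$, then $A\otimes L^\infty\prec B\otimes L^\infty$.*

*(b) If $Z(A)$ is diffuse and $c\in A$, then $(A,c)\equiv(A\otimes L^\infty,c\otimes1)$.*

*Proof.* Variables range over unit balls, and a constant is allowed in the language. We use the maximum norm on $\mathbb R^m$.

*Claim.* For every formula $G(v)$ and $\varepsilon>0$, there are a finite tuple of formulas $\zeta(v)$ and $\delta>0$ with the following property. If $A=\int^\oplus A_x$ and $A'=\int^\oplus A'_x$ are direct integrals of separable tracial algebras over the same standard probability space, then
$$\int\big|\zeta^{A_x}(a_x)-\zeta^{A'_x}(a'_x)\big|\,dx<\delta\ \Longrightarrow\ |G^A(a)-G^{A'}(a')|\le\varepsilon .$$

The integrand is measurable, because quantifiers can be restricted to a countable fibrewise dense family of sections. The claim is clear for traces of \*-polynomials, and it passes through continuous connectives.

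Suppose $\zeta(v,w)$ and $\delta$ work for $G(v,w)$. Take a finite $\delta/4$-net $\Gamma$ in a bounded set containing the values of $\zeta$. Put $\eta_\gamma(v)=\inf_w|\zeta(v,w)-\gamma|$ for $\gamma\in\Gamma$, and assume
$$\int\max_\gamma|\eta_\gamma(a_x)-\eta_\gamma(a'_x)|\,dx<\delta/4 .$$
Given $b$ in the unit ball of $A$, choose measurably $\gamma(x)\in\Gamma$ within $\delta/4$ of $\zeta(a_x,b_x)$. Then $\eta_{\gamma(x)}(a_x)\le\delta/4$. Using the countable family of sections, choose $b'$ in the unit ball of $A'$ with
$$|\zeta(a'_x,b'_x)-\gamma(x)|\le\eta_{\gamma(x)}(a'_x)+\delta/4 .$$
Then $\int|\zeta(a_x,b_x)-\zeta(a'_x,b'_x)|\,dx<\delta$, so $G(a,b)\le G(a',b')+\varepsilon$. By symmetry, $(\eta_\gamma)_\gamma$ and $\delta/4$ work for $\sup_wG$. This proves the claim.

(a) For separable $B$, apply the claim to constant fields. In general, $B\otimes L^\infty$ is the union of the algebras $B_0\otimes L^\infty$ with $B_0$ separable and $A\prec B_0\prec B$. These form an elementary directed system.

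(b) Write $A=\int_X^\oplus A_x$ with $X$ atomless. Then $A\otimes L^\infty$ is the integral of the same field over $X\times[0,1]$. For a tuple of sentences $\zeta$, the function $\zeta^{A_x}$ has the same law on both spaces. So some measure isomorphism $X\cong X\times[0,1]$ makes the two functions $\delta$-close. Apply the claim. ∎

Let $(A,\operatorname{tr},c)$ be tracial with $0\le c\le1$. Let $\gamma\ge0$ be a Borel function with $\operatorname{tr}\gamma(c)=1$, and let $q$ be the support of $\gamma(c)$. We write $A_\gamma$ for the W\*-probability space $(qAq,\operatorname{tr}(\gamma(c)\,\cdot))$.

**Lemma 3.2.** *(a) If $(A,\operatorname{tr},c)\equiv(A',\operatorname{tr},c')$, then $A_\gamma\equiv A'_\gamma$.*

*(b) Let $A,A'$ be separable, injective, of type II₁, with diffuse centres. Suppose the centre-valued spectral distributions of $c$ and $c'$ have the same law. Then for every $\varepsilon>0$ there is a \*-isomorphism $A_\gamma\to A'_\gamma$ matching the states up to $\varepsilon$ in norm.*

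*Proof.* (a) By Keisler–Shelah, there is an isomorphism of tracial ultrapowers sending $c$ to $c'$. It sends $\gamma(c)$ to $\gamma(c')$. By (F1), $(A_\gamma)^U=(A^U)_\gamma$.

(b) Let $\nu_x,\nu'_x$ be the spectral distributions of $c,c'$ in the fibres, and let $S=\{\gamma>0\}$. Passing to $qAq$ weights the base measure by $\nu_x(S)$ and conditions $\nu_x$ on $S$. This preserves the hypotheses, so we may assume $q=q'=1$.

Identify both algebras with $L^\infty\otimes R$. Partition $\operatorname{Prob}[0,1]$ into finitely many Borel sets of diameter less than $\eta$ in the 2-Wasserstein metric $d_2$. Their preimages under $\nu$ and $\nu'$ have equal measures. After a measure-preserving change of variable, $d_2(\nu_x,\nu'_x)<\eta$ almost everywhere.

In a II₁ factor, the $\|\cdot\|_2$-distance between the unitary orbits of two self-adjoint elements is at most the $d_2$-distance of their distributions. Choosing unitaries measurably from a countable dense set, we obtain a trace-preserving isomorphism $\alpha_\eta$ with $\|\alpha_\eta(c)-c'\|_2\le\eta$.

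As $\eta\to0$, we get $\|\alpha_\eta(\gamma(c))-\gamma(c')\|_1\to0$ for continuous $\gamma$. This extends to all integrable $\gamma$, because $c$ and $c'$ have the same distribution. ∎

## 4. The core of an ultrapower

The expectation $E_U$ gives an inclusion $C=c(M)\subset\tilde C=c(M^U)$ and a trace-preserving, $\theta$-equivariant expectation $\tilde E:\tilde C\to C$. For every state $\psi$ on $M$ we have $H_{\psi^U}=H_\psi$.

**Proposition 4.1.** *For any $(M,\varphi)$ we have $Z(C)\subset Z(\tilde C)$, and $\tilde E$ restricts to an equivariant expectation $Z(\tilde C)\to Z(C)$. Moreover, $\Lambda(M^U,\varphi^U)=\Lambda(M,\varphi)$.*

For ultrafilters on $\mathbb N$, the inclusion also follows from [To].

*Proof.* Realize $\tilde C$ in $M^U\otimes B(L^2\mathbb R)$. It is generated by the translations and the operators $(\pi(x)\xi)(t)=\sigma_{-t}(x)\xi(t)$. Fix an orthonormal basis of $L^2(\mathbb R)$. The matrix entries $\pi(x)_{kl}$ have the form $\sigma_g(x)$ with $g\in L^1(\mathbb R)$, so they are computed coordinatewise.

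Let $z\in Z(C)$. Its entries lie in $M$, and it commutes with the translations. Fix $k,m$. The elements
$$a_n=\sum_{l>n}z_{kl}z_{kl}^*,\qquad b_n=\sum_{l>n}z_{lm}^*z_{lm}$$
decrease to $0$ in $M$. Let $x=(x_i)_U$ and $y=(y_i)_U$, with all $x_i,y_i$ contractions. Since $[z,\pi(x_i)]=0$, applying Cauchy–Schwarz to the tails gives
$$\Big|\varphi\Big(y_i\sum_{l\le n}\big(z_{kl}\pi(x_i)_{lm}-\pi(x_i)_{kl}z_{lm}\big)\Big)\Big|\le\varphi(y_ia_ny_i^*)^{1/2}+\varphi(b_n)^{1/2}.$$
Take the limit along $U$, then let $n\to\infty$. By normality, $\varphi^U(y[z,\pi(x)]_{km})=0$. Hence $z\in Z(\tilde C)$.

By bimodularity, $\tilde E$ maps $Z(\tilde C)$ into $Z(C)$. For $x\in pCp$ and $z\in Z(\tilde C)$,
$$\tau(xz)=\tau(x\tilde E(z))=\tau(\operatorname{ctr}(x)\tilde E(z))=\tau(\operatorname{ctr}(x)z).$$
So the centre-valued traces of $pCp$ and $p\tilde Cp$ agree on $pCp$. Now apply (1). ∎

**Proposition 4.2.** *If $M$ is a separable III₀ factor, then $F(M,\varphi)\prec F(M^U,\varphi^U)$.*

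*Proof.* Call a projection $q\in C$ of finite trace *good* if $qCq\prec q\tilde Cq$ for the normalized trace. We must show that $p$ is good.

Apply (F4) with $L=2$ and take a projection $s\in N$ of trace $1$. Transport $\Phi|_{s\mathcal Ms}$ to a state $\psi$ on $M\cong s\mathcal Ms$. By (2), every element with $\sigma^\psi$-spectrum in $[-1,1]$ lies in $M_\psi$. Choose $g\in L^1(\mathbb R)$ whose Fourier transform is $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. Then $\sigma^\psi_g(M)\subset M_\psi$, and therefore $\sigma_g^{\psi^U}(M^U)\subset(M_\psi)^U$.

Let $I_j=[\frac j4,\frac{j+1}4)$ and $q_j=1_{I_j}(H_\psi)$. For $x\in M^U$, the element $q_jxq_j$ has spectrum in $[-\frac14,\frac14]$ under $\operatorname{Ad}e^{itH_\psi}$. Hence $q_jxq_j=q_j\sigma_g^{\psi^U}(x)q_j$. The elements $xe^{itH_\psi}$ span a dense subspace of the core, so
$$q_jCq_j=M_\psi\otimes L^\infty(I_j),\qquad q_j\tilde Cq_j=(M_\psi)^U\otimes L^\infty(I_j),$$
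with product traces. By Lemma 3.1(a), each $q_j$ is good.

Elementary inclusions pass to corners, matrix amplifications and finite direct sums. Therefore goodness passes to:

* subprojections and equivalent projections;
* finite orthogonal sums of equivalent good projections;
* finite sums of centrally orthogonal good projections, by Proposition 4.1.

Goodness also passes to an increasing limit $q^{(n)}\uparrow q$ of finite trace. Indeed, $\|x-q^{(n)}xq^{(n)}\|_2\to0$ uniformly on the unit ball of $q\tilde Cq$, so the values of formulas converge.

Since $\sum_jq_j=1$, there is a central partition of unity $(z_j)$ in $C$ with $z_j$ below the central support of $q_j$. Each $z_jp$ is a countable sum of projections subequivalent to $q_j$. As $C$ is properly infinite, each finite partial sum is subequivalent to a finite sum of orthogonal copies of $q_j$, and so is good. Thus each $z_jp$ is good, and so is $p$. ∎

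## 5. Recovering a III₀ factor from its core

For $T>0$ put $p_T=1_{[0,T)}(H)$, and define the W\*-probability space
$$\mathcal W_T(M,\varphi)=\big(p_TCp_T,\ T^{-1}\tau(e^H\,\cdot)\big).$$
In the notation of Lemma 3.2, this is $F(M,\varphi)_\gamma$ for $\gamma(t)=(Tt)^{-1}1_{(e^{-T},1]}(t)$.

**Theorem 5.1.** *Let $M$ be a separable III₀ factor. For every state $\varphi$ and every $\omega$,*
$$(M,\varphi)^\omega\equiv\prod_{n\to\omega}\mathcal W_n(M,\varphi).$$
*If $M$ is injective, the two sides are isomorphic.*

Approximating III₀ factors by semifinite subalgebras goes back to [C1] and [HS]. Here the approximation must be uniform on spectral subspaces, and the subalgebras must be compared with the canonical spaces $\mathcal W_n$.

*Proof.* Fix $n$ in Steps 1–3, and apply (F4) with $L=n^2$.

**Step 1: a normal form.** We show that, after rescaling $\operatorname{Tr}$,
$$(M,\varphi)\cong(s\mathcal Ms,\Phi(e^{-b}\,\cdot)),\qquad 0<b\le fs,\qquad \varphi(1\{b>f-n\})\le\tfrac1n,\tag{3}$$
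for a projection $s\in N$ and a self-adjoint $b$ affiliated with $sNs$.

Start from $(s_0\mathcal Ms_0,\Phi(d\,\cdot))$ and write $d=e^{-b_0}$ on $s_0$. For $c=n,2n,\dots,n^2$, consider the projections
$$\sum_k1\{f_{k+1}-n<b_0-c\le f_{k+1}\}.$$
They are pairwise orthogonal, because $f_{k+1}-f_k\ge n^2$. Fix a value of $c$ for which the state of this projection is at most $1/n$.

Put $e_k=1\{f_k<b_0-c\le f_{k+1}\}$. These projections commute with $d$ and sum to $s_0$. Choose isometries $v_k\in N$, $k\in\mathbb Z$, with orthogonal ranges, and set
$$w=\sum_kv_ku^ke_k,\qquad b=\sum_kv_k\,\beta^k\big((b_0-c-f_k)e_k\big)\,v_k^* .$$
Then $w^*w=s_0$ and $s:=ww^*\in N$. Since $\beta^k(f_{k+1}-f_k)=f$, we have $0<b\le fs$. By (2), for $y\in s\mathcal Ms$,
$$\Phi(d\,w^*yw)=\sum_k\operatorname{Tr}\big(v_k\beta^k(e^{f_k}de_k)v_k^*\,E(y)\big)=e^{-c}\,\Phi(e^{-b}y).$$
Also, $w^*1\{b>f-n\}w$ is the projection selected above. Replacing $\operatorname{Tr}$ by $e^{-c}\operatorname{Tr}$ gives (3). From now on we identify the two sides of (3).

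**Step 2: a finite subalgebra.** Let $Q_n=sNs$. It is modular-invariant and has type II with diffuse centre. It is finite, since $\operatorname{Tr}(e^{-f}s)\le\operatorname{Tr}(e^{-b})=1$.

Put $g=1\{b\le f-n\}\in M_\varphi$, so that $\varphi(g)\ge1-1/n$. We claim that
$$gM[K]g\subset Q_n\qquad(K<n).\tag{4}$$

Let $y\in gM[K]g$, and let $y_k=E(yu^{-k})u^k$ be its Fourier components. The map $y\mapsto y_k$ is $N$-bimodular and commutes with $\sigma^\varphi$. So $y_k=gy_kg\in M[K]$. For $k\ge1$, (2) gives
$$\sigma^\varphi_t(y_k)=e^{-itb}\,y_k\,e^{-it(f_k-b)} .$$
Here $b\ge0$ and $(f_k-b)g\ge ng$. Hence $y_k$ has spectrum in $(-\infty,-n]$, and so $y_k=0$. Applying this to $y^*$ handles $k\le-1$. This proves (4).

**Step 3: a common subalgebra of $\mathcal W_n$ and $Q_n\otimes L^\infty$.** Let $G=H_\Phi$ be the generator in $c(\mathcal M)$ associated with $\Phi$. Then $N$ and $G$ generate $N\otimes L^\infty(\mathbb R)$, on which $\tau=\operatorname{Tr}\otimes e^{-r}dr$. Moreover, $C=s\,c(\mathcal M)\,s$ and $H=Gs-b$.

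The projection $z=1\{0<G\le f\}$ is central in $N\otimes L^\infty(\mathbb R)$. By (2), $u^{-k}Gu^k=G-f_k$. Therefore
$$u^{-k}zu^k=1\{f_k<G\le f_{k+1}\},$$
which is orthogonal to $z$ for $k\ne0$. The spaces $(N\otimes L^\infty(\mathbb R))u^k$ span a dense subspace of $c(\mathcal M)$, so
$$z\,c(\mathcal M)\,z=z\,(N\otimes L^\infty(\mathbb R)).$$

The projection $p_n$ lies in $Q_n\otimes L^\infty(\mathbb R)$. It is the function $r\mapsto q_r:=1_{(r-n,r]}(b)$. Define
$$D_n=p_n\,(Q_n\otimes L^\infty(\mathbb R))\,p_n\subset\mathcal W_n .$$
This is a modular-invariant subalgebra, and the state of $\mathcal W_n$ restricts to $\varphi\otimes dr/n$ on it. The projection $p'=p_nz$ commutes with $H$, and
$$p'\,\mathcal W_n\,p'\subset D_n,\qquad \tfrac1n\tau(e^Hp')=\tfrac1n\varphi(\min(n,f-b))\ge1-\tfrac1n .\tag{5}$$

For each $a\in[0,n)$, the projections $(q_{a+jn})_{j\in\mathbb Z}$ form a partition of unity in $Q_n$. So the formula
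$$\Psi(y)(a)=\sum_{j\in\mathbb Z}y(a+jn)$$
defines a state-preserving embedding of $D_n$ into $(Q_n\otimes L^\infty[0,n),\ \varphi\otimes da/n)$. Its range is the modular-invariant algebra of all $x$ such that $x(a)$ commutes with every $q_{a+jn}$, for almost every $a$.

Let $2K<n$. Lemma 2.2, applied for each $a$, gives a projection $g'=(g_a)_a$ in the centralizer, of state $1-2K/n$, with
$$g'\,(Q_n\otimes L^\infty[0,n))[K]\,g'\subset\Psi(D_n).\tag{6}$$

**Step 4: ultraproducts.** Apply Lemma 2.1(b) to (4), (5) and (6). As W\*-probability spaces,
$$(M,\varphi)^\omega\cong\prod_\omega Q_n,\qquad \prod_\omega\mathcal W_n\cong\prod_\omega D_n\cong\prod_\omega(Q_n\otimes L^\infty).$$

Write $\varphi|_{Q_n}=\operatorname{tr}(d_n\,\cdot)$ for a tracial state $\operatorname{tr}$, and use the constant $(1+d_n)^{-1}$. Lemmas 3.1(b) and 3.2(a) give $Q_n\equiv Q_n\otimes L^\infty$ as W\*-probability spaces. Łoś's theorem now gives the first assertion.

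If $M$ is injective, so is $Q_n$. Lemma 3.2(b) then gives isomorphisms $Q_n\cong Q_n\otimes L^\infty$ matching the states up to $1/n$. Lemma 2.1(a) gives the second assertion. ∎

## 6. Proofs of Theorems A, B and C

### Proof of Theorem C

If $(M_1,\varphi_1)\equiv(M_2,\varphi_2)$, then $(M_1,\varphi_1)^U\cong(M_2,\varphi_2)^U$ for some $U$. These ultrapowers have isomorphic finite cores. By Proposition 4.2, $F(M_1,\varphi_1)\equiv F(M_2,\varphi_2)$.

Conversely, suppose the finite cores are elementarily equivalent. By Lemma 3.2(a), $\mathcal W_n(M_1,\varphi_1)\equiv\mathcal W_n(M_2,\varphi_2)$ for all $n$. Apply Łoś's theorem and Theorem 5.1. ∎

### Proof of Theorem A

The implication (2)⇒(1) is Łoś's theorem. The implication (1)⇒(3) follows from Keisler–Shelah, (F1) and Proposition 4.1. We prove (3)⇒(2).

*Type III₀.* The finite cores are injective, of type II₁, with diffuse centres. By (1) and Lemma 3.2(b), there are isomorphisms $\mathcal W_n(M_1,\varphi_1)\to\mathcal W_n(M_2,\varphi_2)$ matching the states up to $1/n$. Apply Lemma 2.1(a) and Theorem 5.1.

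*Type III₁.* Here $M_1\cong M_2$. Apply (F2) and Lemma 2.1(a).

*Type III$_\lambda$, $0<\lambda<1$.* We may take $M_1=M_2$. The flow is rotation on a circle. Let $m_i$ be the density of $\hat\varphi_i$, with the circle oriented so that $r_t(x)=m_i(x+t)/m_i(x)$. By (1), $r_t\le e^t$, so $e^{-x}m_i(x)$ is essentially nonincreasing on $\mathbb R$. We may therefore take $m_i$ right-continuous.

The laws of $(r_t)_{t\in\mathbb Q_+}$ agree, so there are points $x_1,x_2$ with
$$m_1(x_1+t)/m_1(x_1)=m_2(x_2+t)/m_2(x_2)$$
for all rational $t\ge0$. By right-continuity this holds for all $t\ge0$. Both densities have integral $1$, so $m_2$ is a rotation of $m_1$. By (F3), after applying an automorphism we have $\hat\varphi_1=\hat\varphi_2$. Apply (F2) and Lemma 2.1(a). ∎

### Proof of Theorem B

We first note that **two similar ergodic flows $X_1,X_2$ have an ergodic common measure-preserving extension**.

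Let $Y$ be any common measure-preserving extension, with expectations $E_i$. Fix probability measures $\mu_i$ in the class of $X_i$, and put $m_i=\mu_i\circ E_i$. Each $E_i$ sends invariant functions to constants. So, under $m_i$, the invariant $\sigma$-algebra of $Y$ is independent of $X_i$.

Disintegrate $m_i$ over this $\sigma$-algebra. Almost every component $m_{i,\xi}$ is ergodic and has the same Radon–Nikodym cocycle as $m_i$ [GS]. By independence, it projects to $\mu_i$. Since $m_1\sim m_2$, we have $m_{1,\xi}\sim m_{2,\xi}$ for almost every $\xi$. Almost any component is thus the required extension.

**(1)⇒(3).** By (F1) the types agree, so by (F3) we may assume both are III₀. Identify $Z(c(M_1^U))$ with $Z(c(M_2^V))$ equivariantly. By Proposition 4.1, this algebra contains $Z(c(M_1))$ and $Z(c(M_2))$, each with an equivariant faithful normal expectation. The separable subalgebra they generate is a common measure-preserving extension.

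**(3)⇒(2).** Only type III₀ needs proof. Let $Y$ be an ergodic common measure-preserving extension of the two flows. It is properly ergodic, since its factors are. By (F3), it is the flow of weights of a separable injective III₀ factor $M_3$.

Take a state $\varphi_i$ on $M_i$ and put $m_i=\hat\varphi_i\circ E_i$. By (1) and equivariance, $m_i\circ\theta_s\ge e^{-s}m_i$ for $s\ge0$. By (F2), $m_i=\hat\chi_i$ for a state $\chi_i$ on $M_3$. The Radon–Nikodym derivatives of $m_i$ are those of $\hat\varphi_i$, so $\Lambda(M_3,\chi_i)=\Lambda(M_i,\varphi_i)$. Theorem A gives $M_1^\omega\cong M_3^\omega\cong M_2^\omega$.

The implication (2)⇒(1) is trivial.

**Invariant probability measures.** Two probability-preserving flows are similar, through their product. An equivalent invariant probability measure lifts to measure-preserving extensions and descends to factors. So these flows form one class.

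**Continuum many classes.** For $0<\alpha<1$, let $(y_j)_{j\in\mathbb Z}$ be independent with $\mathbb P(y_j>t)=t^{-\alpha}$ for $t\ge1$. Let $X_\alpha$ be the flow built under the function $y_0$ over the shift. It is properly ergodic and preserves a $\sigma$-finite measure.

Almost surely, $y_0+\dots+y_{n-1}=n^{1/\alpha+o(1)}$. For the upper bound, if $0<\kappa<\alpha$ then $(\sum_{j<n}y_j)^\kappa\le\sum_{j<n}y_j^\kappa=O(n)$ by the strong law. For the lower bound, if $\kappa>\alpha$ then $\mathbb P(\max_{j<n}y_j\le n^{1/\kappa})\le\exp(-n^{1-\alpha/\kappa})$, which is summable.

Let $g_\alpha$ be the indicator of the strip of height $1$ above the base. It is integrable, and almost everywhere
$$\int_0^Tg_\alpha(\theta_tx)\,dt=T^{\alpha+o(1)} .$$

Suppose $Y$ is an ergodic common measure-preserving extension of $X_\alpha$ and $X_{\alpha'}$. It is properly ergodic, hence conservative. The two invariant measures lift to equivalent invariant $\sigma$-finite measures on $Y$, which are proportional by ergodicity. Hopf's ratio ergodic theorem, applied to the lifts of $g_\alpha$ and $g_{\alpha'}$, forces $\alpha=\alpha'$. By (F3), the flows $X_\alpha$ give continuum many classes. ∎

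## 7. Type III₁

The centralizer of a state on a III₁ factor is not a definable set: $(M^\omega)_{\varphi^\omega}$ is strictly larger than $(M_\varphi)^\omega$ [AG2]. Its theory can nevertheless be computed for the factors $P\otimes R_\infty$.

Call a state on a matrix algebra *rational* if its density has rational eigenvalues. Let $(R_\infty,\rho)$ be the infinite tensor product in which every matrix algebra with every rational state occurs infinitely often. Removing or adding finitely many such tensor factors does not change the pair up to isomorphism.

The centralizer of $\rho$ is a II₁ factor. Indeed, it contains the unitaries that permute finitely many identical tensor factors. These move any finite set of coordinates off itself. So an element $x$ commuting with them satisfies $\|x\|_\rho^2=|\rho(x)|^2$, and is a scalar.

Fix a separable II₁ factor $P$ and a countably incomplete ultrafilter $W$. Put
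$$(M,\varphi)=(P\otimes R_\infty,\operatorname{tr}\otimes\rho),\qquad \mathcal A=(M^W)_{\varphi^W}.$$

**Theorem 7.1.** *$\mathcal A\equiv P\otimes R$ as tracial von Neumann algebras.*

Call a family $(F_i)$ of unital full matrix subalgebras of $R_\infty$ *admissible* if there are states $\rho_i$ with $\lim_W\|\rho_i-\rho\|=0$ and $F_i\subset(R_\infty)_{\rho_i}$. By Lemma 2.1(a), the tracial ultraproduct $\prod_W(P\otimes F_i)$ is then a subalgebra of $\mathcal A$.

**Lemma 7.2.** *Let $(F_i)$ be admissible.*

*(a) For any positive integers $d_i$, there is an admissible family $G_i=F_i\otimes M_{d_i}(\mathbb C)\supset F_i$.*

*(b) For any $x\in\mathcal A$, there is an admissible family $G_i\supset F_i$ with $x\in\prod_W(P\otimes G_i)$.*

*Proof.* Write $R_\infty=F_i\otimes F_i^c$, so that $\rho_i=\operatorname{tr}\otimes\rho_i|_{F_i^c}$. The factor $F_i^c$ is isomorphic to $R_\infty$. By (F2), we may perturb $\rho_i$ by amounts tending to $0$ so that $(F_i^c,\rho_i)\cong(R_\infty,\rho)$. The centralizer of this state is a II₁ factor, which proves (a).

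For (b), view $M^W$ as $\prod_W(M,\operatorname{tr}\otimes\rho_i)$, and write $x=(x_i)_W$. We have $\Sigma_\delta(x)=x$ for every $\delta>0$. By countable incompleteness, we may assume that $x_i$ has spectrum in $[-\delta_i,\delta_i]$, where $0<\delta_i<1/4$ and $\lim_W\delta_i=0$.

Let $K_i\subset F_i^c$ be a long initial finite tensor product. The expectation onto $P\otimes F_i\otimes K_i$ commutes with the modular group. So we may also assume $x_i\in P\otimes F_i\otimes K_i$.

Let $e^{-b_i}$ be the density of $\rho_i|_{K_i}$, and put $\varepsilon_i=\sqrt{\delta_i}$. Apply Lemma 2.2 with $K=\delta_i$ and $T=\varepsilon_i$. It gives a partition of unity $(q_{ij})_j$ by spectral projections of $b_i$ for intervals of length $\varepsilon_i$. It also gives a spectral projection $g_i$ of $b_i$ with $\rho_i(g_i)\ge1-2\varepsilon_i$ and
$$g_ix_ig_i\in P\otimes F_i\otimes B_i,\qquad B_i=\bigoplus_jq_{ij}K_iq_{ij}.$$
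The sequence $(g_ix_ig_i)$ still represents $x$.

On each block $q_{ij}$, the density varies by a factor of at most $e^{\varepsilon_i}$. So there are rational states $\kappa_i$ on $K_i$, with density scalar on each block, such that $\lim_W\|\kappa_i-\rho_i|_{K_i}\|=0$. Replace the tensor factor $\rho_i|_{K_i}$ of $\rho_i$ by $\kappa_i$, and call the result $\rho_i'$.

Again $(F_i^c,\rho'_i)\cong(R_\infty,\rho)$, so its centralizer is a II₁ factor. This factor contains $B_i$, whose minimal projections have rational traces. Hence $B_i$ embeds in a full matrix algebra preserving the trace. Any two trace-preserving embeddings of $B_i$ into a II₁ factor are unitarily conjugate. It follows that $B_i$ lies in a full matrix subalgebra $L_i$ of that centralizer.

The family $G_i=F_i\otimes L_i$ is admissible, as witnessed by $\rho_i'$, and $x\in\prod_W(P\otimes G_i)$. ∎

*Proof of Theorem 7.1.* An admissible family $(F_i)$, together with unital embeddings $\alpha_i:F_i\to R$, defines a trace-preserving isomorphism
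$$\mathcal A\supset\prod_W(P\otimes F_i)\longrightarrow\prod_W(P\otimes\alpha_i(F_i))\subset(P\otimes R)^W .$$
Such maps exist, since we may take $F_i=\mathbb C$. We show that they form a back-and-forth system.

Given $x\in\mathcal A$, take $G_i$ from Lemma 7.2(b). Each $\alpha_i$ extends to $G_i$, because $\alpha_i(F_i)'\cap R$ is a II₁ factor. The extended map has $x$ in its domain.

Given $y\in(P\otimes R)^W$, hyperfiniteness provides full matrix algebras $L_i\subset\alpha_i(F_i)'\cap R$ with $y\in\prod_W(P\otimes\alpha_i(F_i)\otimes L_i)$. By Lemma 7.2(a), the $\alpha_i$ extend to isomorphisms from an admissible family onto $\alpha_i(F_i)\otimes L_i$. The extended map has $y$ in its range.

By induction on formulas, these maps preserve the values of all formulas. Hence $\mathcal A\equiv(P\otimes R)^W\equiv P\otimes R$. ∎

### Proof of Theorem D

(1) The common ultrapower is a $\sigma$-finite III₁ factor, so its theory does not depend on the state. Hence the spaces $(P_k\otimes R_\infty,\operatorname{tr}\otimes\rho)$, $k=1,2$, are elementarily equivalent. By Keisler–Shelah, their ultrapowers along some $W$ are isomorphic as W\*-probability spaces. Taking a further ultrapower, we may assume $W$ is countably incomplete. The isomorphism preserves centralizers, so Theorem 7.1 gives $P_1\otimes R\equiv P_2\otimes R$.

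(2) McDuff's separable II₁ factors $(P_\alpha)_{\alpha\in2^{\mathbb N}}$ satisfy $P_\alpha\cong P_\alpha\otimes R$. They are pairwise not elementarily equivalent by Boutonnet, Chifan and Ioana [BCI]. Apply (1) to the III₁ factors $P_\alpha\otimes R_\infty$.

(3) We adapt the proof of [FHS, Theorem 4.3]. It uses the following result of [NPS]: there is a family of continuum many separable $R^\omega$-embeddable II₁ factors $B_\alpha$, only countably many of which embed in any given separable II₁ factor.

Let $M$ be a separable III₁ factor with a state $\varphi$. Since $M\cong M_n(\mathbb C)\otimes M$, (F2) gives states $\varphi_n\to\varphi$ whose centralizers contain $M_n(\mathbb C)$ unitally. So $(M^\omega)_{\varphi^\omega}$ contains $\prod_\omega M_n(\mathbb C)$, and hence every $B_\alpha$.

By Löwenheim–Skolem, choose a separable $(M_\alpha,\varphi_\alpha)\prec(M,\varphi)^\omega$ containing $B_\alpha$. It is a III₁ factor, and $B_\alpha$ lies in its centralizer. So $x\mapsto xp$ embeds $B_\alpha$ in the separable II₁ factor $p\,c(M_\alpha)\,p$. This corner depends only on the isomorphism class of $M_\alpha$, because $c(M_\alpha)$ is a factor and $\tau(p)=1$. Thus each isomorphism class occurs for only countably many $\alpha$. ∎

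## References

[Aa] J. Aaronson, *An Introduction to Infinite Ergodic Theory*, AMS, 1997.

[AAGHS] H. Ando, J. Arulseelan, I. Goldbring, B. Hart, T. Sinclair, *Totally bounded elements in W\*-probability spaces*, arXiv preprint, 2025.

[AG1] H. Ando, I. Goldbring, *Model theory and Connes' bicentralizer problem*, arXiv:2605.12776.

[AG2] H. Ando, I. Goldbring, *Ultrapowers of spectral subspaces*, arXiv:2605.21873.

[AH] H. Ando, U. Haagerup, *Ultraproducts of von Neumann algebras*, J. Funct. Anal. 266 (2014).

[BCI] R. Boutonnet, I. Chifan, A. Ioana, *II₁ factors with nonisomorphic ultrapowers*, Duke Math. J. 166 (2017).

[BY] I. Ben Yaacov, *On theories of random variables*, Israel J. Math. 194 (2013).

[C1] A. Connes, *Une classification des facteurs de type III*, Ann. Sci. École Norm. Sup. 6 (1973).

[C2] A. Connes, *Classification of injective factors*, Ann. of Math. 104 (1976).

[CS] A. Connes, E. Størmer, *Homogeneity of the state space of factors of type III₁*, J. Funct. Anal. 28 (1978).

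[CT] A. Connes, M. Takesaki, *The flow of weights on factors of type III*, Tôhoku Math. J. 29 (1977).

[D] Y. Dabrowski, *Continuous model theories for von Neumann algebras*, arXiv:1508.03202.

[FG] I. Farah, S. Ghasemi, *Preservation of elementarity by tensor products of tracial von Neumann algebras*, arXiv preprint.

[FHS] I. Farah, B. Hart, D. Sherman, *Model theory of operator algebras III*, Bull. Lond. Math. Soc. 46 (2014).

[GH] I. Goldbring, C. Houdayer, *Existentially closed W\*-probability spaces*, arXiv:2108.09223.

[GS] G. Greschonig, K. Schmidt, *Ergodic decomposition of quasi-invariant probability measures*, Colloq. Math. 84/85 (2000).

[H] U. Haagerup, *Connes' bicentralizer problem and uniqueness of the injective factor of type III₁*, Acta Math. 158 (1987).

[HS] U. Haagerup, E. Størmer, *Equivalence of normal states on von Neumann algebras and the flow of weights*, Adv. Math. 83 (1990).

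[K] W. Krieger, *On ergodic flows and the isomorphism of factors*, Math. Ann. 223 (1976).

[NPS] R. Nicoara, S. Popa, R. Sasyk, *On II₁ factors arising from 2-cocycles of w-rigid groups*, J. Funct. Anal. 242 (2007).

[Ta] M. Takesaki, *Theory of Operator Algebras II*, Springer, 2003.

[To] R. Tomatsu, *Ultraproducts of crossed product von Neumann algebras*, Illinois J. Math. 61 (2017).
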